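\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Axial symmetry and minimizing Lawson cones in the thin one-phase problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
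We study global solutions of the thin (or fractional) one-phase problem for an arbitrary exponent $s\in(0,1)$. Fern\'andez-Real and Ros-Oton proved that axially symmetric stable cones are one-dimensional if $n\le5$, and conjectured that all stable cones are one-dimensional if $n\le 6$.

We first extend their theorem to $n=6$ and remove the homogeneity assumption. No regularity of the free boundary is needed.

We then prove that, for every $s\in(0,1)$ and all $p\ge4$, $q\ge3$, there is an $O(p)\times O(q)$-invariant minimizing cone in $\R^{p+q}$. Hence minimizers with an isolated singularity exist in every dimension $n\geq 7$, and the range $n\le6$ in the conjecture cannot be enlarged for any $s$.
\end{abstract}

\maketitle

\section{Introduction}

The regularity of free boundaries for the Alt--Caffarelli functional
\[
\int\big(|\nabla u|^2+\chi_{\{u>0\}}\big)
\]
is governed by its homogeneous minimizers. These are flat for $n=2$ \cite{AC81}, for $n=3$ \cite{CJK04}, for $n=4$ \cite{JS15} and, by the recent preprint \cite{Ope26}, for $n=5,6$. In $\R^7$ there is a singular one, found by De Silva and Jerison \cite{DJ09}.

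This paper is about the fractional version of the problem, introduced by Caffarelli, Roquejoffre and Sire \cite{CRS10}. Here the singular set of a minimizer has dimension at most $n-k_s^*$, where $k_s^*$ is the lowest dimension containing a singular minimizing cone, and $k_s^*\ge3$; see \cite{DS15,EKPSS21}. The question behind our results is:
\[
\textit{Is seven the critical dimension for every }s\in(0,1)\textit{?}
\]

\subsection{The energy functional}
Fix $s\in(0,1)$ and $\Lambda>0$. For a ball $B\subset\R^n$, let
\[
\J_B(v)=\frac{c_{n,s}}2\iint_{\R^{2n}\setminus(B^c)^2}\frac{(v(x)-v(\bar x))^2}{|x-\bar x|^{n+2s}}\,dx\,d\bar x+\Lambda^2|\{v>0\}\cap B|,
\]
where $c_{n,s}$ is the normalizing constant of $(-\Delta)^s$. We work with functions satisfying
\begin{equation}\label{eq.class}
u\ge0,\qquad [u]_{C^s(\R^n)}<\infty,\qquad (-\Delta)^su=0\ \text{ in }\{u>0\}.
\end{equation}
Such a function is a \emph{global minimizer} if $\J_B(u)\le\J_B(v)$ for every ball $B$ and every $v$ with $v-u\in H^s(\R^n)$ and $v=u$ outside $B$. It is a \emph{stable solution} if, for every $B$ and $\Psi\in C_c^\infty(B;\R^n)$,
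\begin{equation}\label{eq.stable}
\J_B\big(u\circ({\rm Id}+\eps\Psi)\big)\ge\J_B(u)-o(\eps^2)\qquad\text{as }\eps\to0.
\end{equation}
This covers the stable solutions of \cite{FR24}, for which the first derivative in $\eps$ vanishes and the second is nonnegative.

\subsection{Axially symmetric solutions}
Fern\'andez-Real and Ros-Oton \cite{FR24} computed the second variation at solutions with a smooth free boundary. They used it to show that stable solutions which are $s$-homogeneous and axially symmetric are one-dimensional when $n\le5$. For $n=6$ they proposed a numerical test. They also conjectured that every stable cone in dimension $n\le6$ is one-dimensional.

Our first result settles the axially symmetric case in dimension six, for solutions that need not be homogeneous.

\begin{thm}\label{thm.axial}
Let $s\in(0,1)$, $2\le p<n$ and $(n-2)^2\le4(p-1)$. Let $u$ be a stable solution in $\R^n$ that is invariant under rotations of the first $p$ variables. Then $u$ does not depend on these variables.

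In particular, if $3\le n\le6$, every axially symmetric stable solution is one-dimensional.
\end{thm}

In $\R^4$ the theorem only asks for invariance under the rotations of one plane. For $s=1$, the analogous statement for axially symmetric cones in dimensions $n\le 6$ is in \cite{CJK04}, and it fails for $n=7$ by \cite{DJ09}.

\subsection{Minimizing cones}
Our main result produces singular minimizers from dimension seven on. Write $x=(x',x'')\in\R^p\times\R^q$ and $n=p+q$.

\begin{thm}\label{thm.main}
Let $s\in(0,1)$, and assume that
\begin{equation}\label{eq.range}
p\ge4,\ q\ge3,\qquad\text{or}\qquad p\ge3,\ q\ge2,\ n\ge11.
\end{equation}
Then there are $\alpha\in(0,1)$ and an $s$-homogeneous, $O(p)\times O(q)$-invariant global minimizer $u$ in $\R^n$ such that
\[
\{u>0\}=\big\{(1-\alpha)|x'|^2>\alpha|x''|^2\big\}.
\]
In each ball, $u$ is the only minimizer with its exterior data.
\end{thm}

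\begin{cor}\label{cor.seven}
For every $s\in(0,1)$ we have $k_s^*\le7$. In every dimension $n\ge7$ there are a global minimizer with an isolated singularity and a global minimizer whose singular set has dimension $n-7$.
\end{cor}

We know of no singular minimizer in the literature for $s<1$. For $s=1$, cones with this symmetry were studied by Hong \cite{Hon15}. Firester, Tsiamis and Wang proved that they are strictly stable for $n\ge7$ \cite{FTW26a}, and minimizing for a large set of pairs $(p,q)$ \cite{FTW26b}. In \cite{FTW26a} they also indicate how stability should carry over to $s$ close to $1$. For the fractional perimeter of small order, the Lawson cone in $\R^4\times\R^3$ is stable by \cite{DDW18} and minimizing by a recent theorem of Palatucci \cite{Pal26}. Our proof is not perturbative in $s$, and its numerical inequalities can all be checked by hand.

\begin{rem}
We do not prove the conjecture of \cite{FR24} for cones without symmetry, so the inequality $k_s^*\ge7$ is not established here. Nor do we decide minimality for pairs outside \eqref{eq.range}, which include the axially symmetric cones.
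\end{rem}

\subsection{Ideas of the proofs}
Theorem~\ref{thm.axial} starts from the inequality of \cite[Proposition 6.1]{FR24}, whose idea goes back to \cite{CC04}. We obtain it from an exact formula for domain variations, which needs no smooth free boundary. We then test it with a power of the distance to the origin, where \cite{FR24} uses the distance to the axis. This leaves a positive remainder even when $n=6$.

The proof of Theorem~\ref{thm.main} has three parts. First, the extension $U$ of the cone separates in sphero-conal coordinates. (These coordinates are classical; see \cite{Vol06} for their use with weighted Laplacians.) The logarithmic derivatives of the two factors solve Riccati equations, which we study by comparison with straight lines.

Second, let $\rho_1=|x'|$ and $\rho_2=|x''|$. The function
\[
\Big(\frac{\rho_1}{|U_{\rho_1}|}+\frac{\rho_2}{|U_{\rho_2}|}\Big)^{-1}
\]
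solves a linear equation whose potential involves only the direction of $\nabla_xU$ and its derivatives. The Riccati equations let us bound this potential.

Third, we use that function to build a calibration. It is a vector field in the space of graphs, as in \cite{ABD03}, and its divergence has a sign on each side of the graph of $U$, as in \cite{DP09}. To define it at a point $(\tilde X,t)$, we increase $\rho_1$ or $\rho_2$ until $U$ takes the value $t$, and we correct the gradient found there. By convexity, the nonlinear conditions reduce to two polynomial inequalities in one variable.

\subsection{Structure of the paper}
Section~\ref{sec.prelim} recalls the extension, and Section~\ref{sec.axial} proves Theorem~\ref{thm.axial}. The cones are constructed in Section~\ref{sec.cones} and estimated in Section~\ref{sec.est}. Section~\ref{sec.cal} contains the calibration and the proofs of Theorem~\ref{thm.main} and Corollary~\ref{cor.seven}.

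\section{Preliminaries}\label{sec.prelim}

We write $X=(x,y)\in\R^{n+1}_+$ and
\[
a=1-2s,\qquad L_a=\dv(y^a\nabla\,\cdot\,),\qquad d_s=2^{2s-1}\frac{\Gamma(s)}{\Gamma(1-s)}.
\]
Let $u$ satisfy \eqref{eq.class}, and let $U$ be its Caffarelli--Silvestre extension \cite{CS07}. Then $U$ has finite $C^s$ seminorm, $L_aU=0$ for $y>0$, and $y^aU_y=0$ on $\{u>0\}\times\{0\}$. The extended energy is
\[
\I(V)=d_s\int y^a|\nabla V|^2\,dX+\Lambda^2|\{V(\cdot,0)>0\}|.
\]
If $V-U$ has compact support in $\overline{\R^{n+1}_+}$, the difference $\I(V)-\I(U)$ is computed in a large half-ball.

\begin{lem}\label{lem.ext}
For $X_0\in\{y=0\}$ and $R>0$,
\begin{equation}\label{eq.growth}
\int_{B_R^+(X_0)}y^a|\nabla U|^2\le CR^n.
\end{equation}
Moreover, if $w\in H^s(\R^n)$ vanishes outside $B$, then
\begin{equation}\label{eq.equiv}
\J_B(u+w)-\J_B(u)=\inf_W\big\{\I(U+W)-\I(U)\big\},
\end{equation}
where $W$ ranges over compactly supported functions of finite energy with trace $w$. Cutting off the extension of $w$ at larger and larger radii gives a minimizing sequence.
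\end{lem}

\begin{proof}
Let $\zeta$ be a cutoff between $B_R(X_0)$ and $B_{2R}(X_0)$. If $u$ vanishes somewhere in the larger ball, then $U\le CR^s$ there. In this case we test the equation with $\zeta^2(U-\eps)_+$ and let $\eps\downarrow0$. Otherwise we test it with $\zeta^2(U-U(X_0))$. Both cases give \eqref{eq.growth}.

For \eqref{eq.equiv}, expand the squares on both sides. The cross term $d_s\int y^a\nabla U\cdot\nabla W$ equals the $H^s$ product of $u$ and $w$, whatever $W$ is. Also $d_s\int y^a|\nabla W|^2\ge[w]_{H^s}^2$, with equality for the extension of $w$. This extension is $O(|X|^{-n})$ at infinity, so the cost of cutting it off tends to zero.
\end{proof}

\section{Axially symmetric stable solutions}\label{sec.axial}

In this section $u$ is as in Theorem~\ref{thm.axial}. Let $\rho$ be the norm of the first $p$ variables, let $Z$ denote the remaining ones (including $y$), and put $A=U_\rho$.

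\begin{prop}\label{prop.stab}
For every $\eta=\eta(\rho,Z)\in C_c^\infty(\overline{\R^{n+1}_+})$,
\begin{equation}\label{eq.stab}
(p-1)\int y^aA^2\frac{\eta^2}{\rho^2}\le\int y^aA^2|\nabla\eta|^2.
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1.} Suppose that $\eta$ vanishes near $\{\rho=0\}$, and let $V(\rho,Z)=U(\rho+\eps\eta,Z)$. By \eqref{eq.stable} and \eqref{eq.equiv}, $\I(V)-\I(U)\ge-o(\eps^2)$.

Inverting the change of variables, we have $V(\rho+\phi,Z)=U(\rho,Z)$ with $\phi=-\eps\eta+O(\eps^2)$ in $C^1$. At corresponding points, $\nabla V=\nabla U-A\nabla\phi/(1+\phi_\rho)$. Put
\[
\mathcal K(\rho,\phi)=\frac{(\rho+\phi)^p-\rho^p}{p\rho^{p-1}}=\phi+\frac{p-1}{2\rho}\phi^2+\cdots,\qquad K(X)=\mathcal K(\rho,\phi(X)).
\]
The Jacobian is $(1+\phi/\rho)^{p-1}(1+\phi_\rho)=1+\dv(K\nabla\rho)$, and $\nabla K=(1+\phi/\rho)^{p-1}\nabla\phi+\mathcal K_\rho\nabla\rho$. Therefore
\[
\I(V)-\I(U)=\mathcal L(K)+d_s\int y^aA^2\Big[\Big(1+\frac\phi\rho\Big)^{p-1}\frac{|\nabla\phi|^2}{1+\phi_\rho}+2\mathcal K_\rho\Big],
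\]
where $\mathcal L$ is the linear functional
\[
\mathcal L(K)=d_s\int y^a\big(|\nabla U|^2\dv(K\nabla\rho)-2A\nabla U\cdot\nabla K\big)+\Lambda^2\int_{\{u>0\}}\dv(K\nabla\rho)\,dx.
\]
The term of order $\eps$ gives $\mathcal L(\eta)=0$. This holds for every $\eta$ of the kind considered, so $\mathcal L(K)=0$ too. The term of order $\eps^2$ is then \eqref{eq.stab}.

{\bf Step 2.} On bounded sets, $\int_{\{\rho<\delta\}}y^aA^2\le C\delta^p$. For the part where $y<\delta$, this follows from \eqref{eq.growth} and a covering by $C\delta^{p-n}$ balls. For $y>\delta$, it follows from $|A|\le C\rho y^{s-2}$, which holds because $A=0$ on $\{\rho=0\}$ and $|D^2U|\le Cy^{s-2}$. Since $p\ge2$, a logarithmic cutoff in $\rho$ removes the restriction on the support of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.axial}]
Let $\eta_0=(1+|X|^2)^{-(n-2)/4}$. By the assumption on $n$ and $p$, we have $|\nabla\eta_0|^2\le(p-1)\eta_0^2/|X|^2$. Apply \eqref{eq.stab} to $\eta_0$ times a radial cutoff between $B_R$ and $B_{2R}$, with $R\ge1$. Since $\rho\le|X|$, we get
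\begin{equation}\label{eq.rem}
\int_{B_R^+}y^aA^2\eta_0^2\Big(\frac1{\rho^2}-\frac1{|X|^2}\Big)\le C\gamma(R),\qquad\gamma(R):=R^{-n}\int_{B_{2R}^+\setminus B_R^+}y^aA^2.
\end{equation}
By \eqref{eq.growth}, $\gamma$ is bounded. So the integral on the left converges over the whole half-space.

We claim that $\gamma(R)\to0$. Fix $\delta>0$. On the part of the annulus where $|Z|\ge\delta R$, we have $\eta_0^2(\rho^{-2}-|X|^{-2})\ge c\delta^2R^{-n}$. Its contribution to $\gamma(R)$ is thus bounded by the tail of a convergent integral. The rest of the annulus is covered by $C\delta^{-p}$ balls of radius $2\delta R$ centered on $\{y=0\}$. By \eqref{eq.growth}, it contributes at most $C\delta^{n-p}$. As $p<n$, the claim follows.

Letting $R\to\infty$ in \eqref{eq.rem} gives $A\equiv0$.
\end{proof}

\section{Construction of the cones}\label{sec.cones}

From now on $p\ge3$, $q\ge2$ and $n=p+q$.

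\subsection{Two Riccati equations}
Given $\alpha\in(0,1)$, put $\beta=1-\alpha$, $\xi=\alpha+\ell$ and $\Pi=\xi(1-\xi)$. Consider
\begin{equation}\label{eq.ric}
2\Pi w'+(p-n\xi)w+\sigma\,\frac{\Pi w^2-\alpha\beta}{\ell}+N=0\quad\text{for }0<\ell<\beta,\qquad w(0)=1.
\end{equation}
The \emph{first problem} is \eqref{eq.ric} with $\sigma=s$. The \emph{second problem} is obtained by exchanging $p$ with $q$ and $\alpha$ with $\beta$, and taking $\sigma=-s$. In both problems
\[
0<|\sigma|<1,\qquad p-\sigma>2,\qquad q+\sigma>2,
\]
and arguments written with $\sigma$ apply to both. For $k>0$, define
\[
\cP_k(\ell)=(p-n\xi)L+\sigma\,\frac{\Pi-\alpha\beta L^2}{\ell}+NL^2-2k\Pi,\qquad L=1+k\ell.
\]
This is a polynomial of degree at most two, and its coefficient of $\ell^2$ is $k(Nk-n+2)$.

\begin{lem}\label{lem.ric}
There are $N$, depending continuously on $\alpha$, and $w$, analytic on $[0,\beta]$, that solve \eqref{eq.ric}. For each $k>0$, the polynomial $\cP_k$ changes sign in $(0,\beta)$ or vanishes identically. Moreover,
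\begin{equation}\label{eq.N}
q+\sigma-(n-2)\beta<N<(q+\sigma)\alpha,\qquad\text{and}\qquad w<\alpha/\xi\ \text{ in }(0,\beta).
\end{equation}
\end{lem}

\begin{proof}
The substitution $\sigma(w-1)=2\ell Y'/Y$ turns \eqref{eq.ric} into
\[
4\ell\Pi Y''+\big(4(1+\sigma)\Pi+2\ell(p-n\xi)\big)Y'+\sigma\big(p-n\xi+\sigma(\beta-\alpha-\ell)+N\big)Y=0.
\]
This is a Sturm--Liouville problem of Jacobi type, with eigenvalue $\sigma N$, integrable weight $\ell^\sigma\xi^{p/2-1}(1-\xi)^{q/2-1}$ and bounded potential. Let $Y$ be the first eigenfunction for the natural boundary conditions. It is positive in $(0,\beta)$. Both endpoints are regular singular points, and the natural conditions select the exponent $0$. So $Y$ is analytic and positive on $[0,\beta]$, and we normalize $Y(0)=1$. After rescaling the interval to $[0,1]$, the Rayleigh quotient shows that $N$ is continuous in $\alpha$.

Next, let $L=1+k\ell$ and
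\[
\omega=\xi^{p/2}(1-\xi)^{q/2}\exp\int\frac{\sigma(w+1/L)}{2\ell}\,d\ell.
\]
By \eqref{eq.ric},
\begin{equation}\label{eq.comp}
\big(\omega\,(w-1/L)\big)'=-\frac{\omega\,\cP_k}{2\Pi L^2}.
\end{equation}
The function $\omega(w-1/L)$ is $O(\ell^{1+\sigma})$ at $0$ and vanishes at $\beta$. This proves the claim on $\cP_k$.

Finally,
\[
\cP_{1/\alpha}=\frac\xi\alpha\Big[p-\sigma-2-\Big(n-2-\frac N\alpha\Big)\xi\Big].
\]
The bracket is affine in $\xi$, is positive at $\xi=0$, and changes sign in $(\alpha,1)$. So it is positive at $\xi=\alpha$ and negative at $\xi=1$, which gives the bounds on $N$. By \eqref{eq.comp}, $\omega(w-\alpha/\xi)$ first decreases and then increases, so it is negative.
\end{proof}

We attach the index $i=1,2$ to the objects of the two problems. Thus $w_1$ is a function of $\ell_1\in[0,\beta]$, and $w_2$ is a function of $\ell_2\in[0,\alpha]$.

\begin{prop}\label{prop.ode}
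There is $\alpha\in(0,1)$ for which $N_1=N_2=:N$. It satisfies
\begin{equation}\label{eq.alpha}
\alpha>\frac{p-s}{2n-2-p+s},\qquad\beta>\frac{q+s}{2n-2-q-s}.
\end{equation}
For this $\alpha$, the functions $w_i$ are positive. Write $\varphi_i=1/w_i=1+\ell_ik_i(\ell_i)$. Then $k_1$ and $k_2$ are increasing, and
\begin{equation}\label{eq.slopes}
\alpha k_1\ge1,\qquad\beta k_2\ge1,\qquad k_i\le\frac{n-2}N,\qquad k_i\le\varphi_i'\le\frac{\varphi_1(\ell_1)+\varphi_2(\ell_2)}{\ell_1+\ell_2}.
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1.} By \eqref{eq.N}, $N_1<(q+s)\alpha$ and $N_2>p-s-(n-2)\alpha$. So $N_1<N_2$ whenever the first inequality in \eqref{eq.alpha} fails. In the same way, $N_1>N_2$ whenever the second one fails. By continuity there is an $\alpha$ with $N_1=N_2$, and it satisfies \eqref{eq.alpha}. Adding the two lower bounds in \eqref{eq.N} gives $N>1$.

At $\ell=\beta$, the equation gives $w(\beta)=(N-\sigma\alpha)/q>0$. Regard \eqref{eq.ric} as a linear equation for $w$ with right-hand side $\sigma\alpha\beta/\ell-N$. This function changes sign at most once, from positive to negative. So $w$, multiplied by a positive integrating factor, has no interior minimum. Since $w$ is positive near both endpoints, $w>0$. The first two bounds in \eqref{eq.slopes} now follow from \eqref{eq.N}.

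{\bf Step 2.} Take either problem as the first one, with its own $\sigma$. Define $\varphi(\ell)=\varphi_1(\ell)$ on $(0,\beta]$ and $\varphi(\ell)=-\varphi_2(-\ell)$ on $[-\alpha,0)$. We call these the right and left branches. Both solve
\[
2\ell\Pi\varphi'=(N\ell-\sigma\alpha\beta)\varphi^2+\ell(p-n\xi)\varphi+\sigma\Pi,
\]
and
\[
\varphi(0^\pm)=\pm1,\qquad\varphi(\beta)=\frac q{N-\sigma\alpha},\qquad\varphi(-\alpha)=-\frac p{N+\sigma\beta}.
\]
Let $L=c+k\ell$ be a line with $L(-\alpha)<0<L(\beta)$, and let $d=\varphi-L$. Then
\begin{equation}\label{eq.d}
2\ell\Pi d'=Cd+\cR,
\end{equation}
where
\begin{align*}
C&=(N\ell-\sigma\alpha\beta)(\varphi+L)+\ell(p-n\xi),\\
\cR&=(N\ell-\sigma\alpha\beta)L^2+\ell(p-n\xi)L+\sigma\Pi-2k\ell\Pi.
\end{align*}
Here $\cR$ is a polynomial of degree at most three, and $\cR(0)=\sigma\alpha\beta(1-c^2)$.

On each branch choose $\mu>0$ with $\mu'/\mu=-C/(2\ell\Pi)$, so that $(\mu d)'=\mu\cR/(2\ell\Pi)$. By Rolle's theorem, $\cR$ vanishes between two zeros of $\mu d$ on the same branch. We have
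\[
C(\beta)=\beta(N-\sigma\alpha)L(\beta)>0,\qquad C(-\alpha)=-\alpha(N+\sigma\beta)L(-\alpha)>0.
\]
Hence $\mu\to0$ at $\beta$ and at $-\alpha$. Also $\mu\asymp|\ell|^{\sigma(c\pm1)/2}$ as $\ell\to0^\pm$. We record two consequences.
\begin{itemize}
\item[(a)] $\cR$ has at most three zeros. Otherwise $\cR\equiv0$, so $d\equiv0$ on both branches, contrary to $\varphi(0^+)\ne\varphi(0^-)$.
\item[(b)] If $d(\ell_0)=0$ with $\ell_0\in[-\alpha,0)$, then $\cR$ has a zero in $[-\alpha,\ell_0]$. For $\ell_0=-\alpha$ this is read off \eqref{eq.d}.
\end{itemize}

{\bf Step 3.} Fix $\ell_*\in(0,\beta)$, and let $L=1+k\ell$ with $k=k_1(\ell_*)>1/\alpha$. Then $\cR=\ell\cP_k$, and $\mu d$ vanishes at $0^+$, $\ell_*$ and $\beta$. So $\cP_k$ has a zero in $(0,\ell_*)$ and another in $(\ell_*,\beta)$. By (a) and (b), $L$ lies strictly above the left branch. In particular,
\[
\cP_k(-\alpha)=L(-\alpha)\big(p+(N+\sigma\beta)L(-\alpha)\big)<0.
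\]
Thus $\cP_k$ is strictly concave, which means $k<(n-2)/N$. Moreover $2\ell\Pi k_1'=\cP_k>0$ at $\ell_*$. So $k_1$ is increasing and $\varphi_1'\ge k_1$.

{\bf Step 4.} The last bound in \eqref{eq.slopes} says that the tangent line $L=c+k\ell$ at each $\ell_*\in(0,\beta)$ lies above the left branch. By Step 3, $c<1$ and $L(-\alpha)<0<L(\beta)$. Also by Step 3, $L$ lies strictly above the closed left branch when $\ell_*$ is small.

Suppose that there is a first $\ell_*<\beta$ for which $L$ touches the closed left branch, say at $\ell_0\in[-\alpha,0]$. Then $c\ge-1$. The polynomial $\cR$ vanishes at $\ell_*$ by \eqref{eq.d}, and somewhere in $(\ell_*,\beta)$.

If $c=-1$, then $\cR(0)=0$. In addition $\mu d\to0$ at $0^-$, so $\cR$ has a zero in $(-\alpha,0)$.

If $|c|<1$, then $\cR$ has a zero in $[-\alpha,\ell_0]$ by (b). When $\sigma>0$ we have $\mu(0^+)=0$, which gives a zero in $(0,\ell_*)$. When $\sigma<0$ we have $\mu(0^-)=0$, which gives a zero in $(\ell_0,0)$.

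In every case $\cR$ has four zeros, contradicting (a).
\end{proof}

In dimension seven we need some numerical information as well.

\begin{lem}\label{lem.seven}
If $(p,q)=(4,3)$, then $\alpha,\beta\ge\frac13$ and $2\le k_i\le\frac{25}6$ for $i=1,2$.
\end{lem}

\begin{proof}
By \eqref{eq.alpha}, we have $\alpha,\beta\ge\frac13$, $\alpha<\frac{6-2s}{9-s}$ and $\beta<\frac12+\frac{3s}{16}$.

{\bf Step 1.} In either problem let $\kappa=k(0)$. Then $\cP_\kappa(0)=0$, that is,
\begin{equation}\label{eq.Nk}
N=2(1+\sigma)\alpha\beta\kappa-(p-7\alpha)-\sigma(\beta-\alpha).
\end{equation}
The polynomial $\cP_\kappa$ is strictly concave and has a zero in $(0,\beta)$, so $\cP_\kappa'(0)>0$. After eliminating $N$ with \eqref{eq.Nk}, this reads
\[
(4+3\sigma)\alpha\beta\kappa^2-\big(p-7\alpha+2(1+\sigma)(\beta-\alpha)\big)\kappa-7-\sigma>0.
\]
As a function of $\kappa$, the left-hand side is convex and negative at $0$. We now use $\alpha\beta\le\frac14$ and the upper bounds on $\alpha$ and $\beta$. In the first problem, its value at $2$ is at most $(22+8s)\alpha-15-2s<0$. In the second problem, its value at $2.3$ is at most $-0.56+1.78s-1.72s^2<0$. Hence $k_1>2$ and $k_2>2.3$.

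{\bf Step 2.} By \eqref{eq.slopes}, it remains to prove $N\ge1.2$. Let $\alpha_0=0.56-0.2s$, and suppose first that $\alpha\le\alpha_0$. By \eqref{eq.Nk} for the second problem,
\[
N\ge4.6(1-s)\alpha\beta+4-7\alpha-s(1-2\alpha).
\]
The right-hand side decreases with $\alpha$. At $\alpha_0$ it equals
\[
1.2+(1-s)(0.01344+0.5104s-0.184s^2)\ge1.2.
\]

{\bf Step 3.} Suppose now that $\alpha\ge\alpha_0$ and $N<1.2$. In the first problem take $k=b/\beta$ with $b=\frac54+s$, and write $\ell=\beta t$. Then
\begin{align*}
-\cP_k={}&2b(\alpha+\beta t)(1-t)-(1+bt)(4-7\alpha-7\beta t)\\
&-s\big(\beta-\alpha-\beta t-\alpha b(2+bt)\big)-N(1+bt)^2.
\end{align*}
For $t\in[0,1]$, this increases with $\alpha=1-\beta$ and decreases with $N$. At $\alpha=\alpha_0$ and $N=1.2$ it equals $C_0(1-t)+C_1t-C_2t(1-t)$, where
\begin{align*}
C_0&=0.12+0.74s-0.18s^2-0.4s^3\ge0.12,\\
C_1&=(2.25+s)(0.3+0.06s+0.11s^2-0.2s^3)\ge(2.25+s)(0.3-0.03s)\ge0.675,\\
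C_2&=(1.25+s)(0.7-0.2s)\le1.125.
\end{align*}
So $-\cP_k\ge0.12-0.57t+1.125t^2>0$ on $[0,1]$. This contradicts Lemma~\ref{lem.ric}.
\end{proof}

\subsection{The solution}
Fix $\alpha$ as in Proposition~\ref{prop.ode}, and let $\rho_1=|x'|$, $\rho_2=|x''|$. The sphero-conal coordinates are the $0$-homogeneous functions $\ell_1\in[0,\beta]$ and $\ell_2\in[0,\alpha]$ defined by
\begin{equation}\label{eq.coord}
\ell_1-\ell_2=\frac{\beta\rho_1^2-\alpha\rho_2^2+(\beta-\alpha)y^2}{|X|^2},\qquad\ell_1\ell_2=\frac{\alpha\beta y^2}{|X|^2}.
\end{equation}
The sum $z=\ell_1+\ell_2\le1$ vanishes exactly on $\Sigma=\{y=0,\ \beta\rho_1^2=\alpha\rho_2^2\}$. Outside $\Sigma$, the $\ell_i$ are smooth functions of $(x,y^2)$. Put
\[
\xi_1=\alpha+\ell_1,\qquad\xi_2=\alpha-\ell_2,\qquad\Pi_i=\xi_i(1-\xi_i),\qquad\tau_i=\ell_i/z.
\]
On $\{|X|=1\}$ we have
\begin{equation}\label{eq.metric}
\rho_1^2=\frac{\xi_1\xi_2}\alpha,\qquad\rho_2^2=\frac{(1-\xi_1)(1-\xi_2)}\beta,\qquad\nabla\xi_1\cdot\nabla\xi_2=0,\qquad|\nabla\xi_i|^2=4\tau_i\Pi_i.
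\end{equation}
Let $(p_i,\alpha_i,\sigma_i)$ be $(p,\alpha,s)$ for $i=1$ and $(q,\beta,-s)$ for $i=2$. For $f=f(\ell_1,\ell_2)$ we have $y^{-a}L_af=z^{-1}(\mathcal D_1+\mathcal D_2)f$ on the unit sphere, where
\[
\mathcal D_i=4\ell_i\Pi_i\,\partial_{\ell_i}^2+\big(4(1-s)\Pi_i+2\ell_i(p_i-n\alpha_i-n\ell_i)\big)\partial_{\ell_i}.
\]

With $Y_i$ from the proof of Lemma~\ref{lem.ric} and $c_0=\Lambda/\Gamma(1+s)$, define
\begin{equation}\label{eq.U}
U=c_0(4\alpha\beta)^{-s/2}|X|^sF_1(\ell_1)F_2(\ell_2),\qquad F_1=\ell_1^sY_1,\quad F_2=Y_2,
\end{equation}
and let $u=U(\cdot,0)$. Since $2\ell_iF_i'/F_i=s+\sigma_iw_i$, equation \eqref{eq.ric} gives
\[
\mathcal D_iF_i/F_i=-\sigma_iN+s^2(2\alpha_i-1+\ell_i)+s(p_i-n\alpha_i-n\ell_i).
\]
These two expressions add up to $-s(n-s)z$, so $L_aU=0$. We also have $\{u>0\}=\{\beta\rho_1^2>\alpha\rho_2^2\}$, and $U$ is smooth in $(x,y^2)$ wherever it is positive.

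On the unit sphere, $|\nabla\log U|^2\le C/(\ell_1z)=C/(\ell_1^2+\alpha\beta y^2)$ and $\ell_1\asymp U^{1/s}$. By homogeneity,
\begin{equation}\label{eq.grad}
|\nabla U|\le\frac{CU}{U^{1/s}+y}\qquad\text{in }\R^{n+1}_+.
\end{equation}
So $U^{1/s}$ is Lipschitz. As $U$ grows more slowly than $|X|^{2s}$, it is the extension of $u$, and $u$ satisfies \eqref{eq.class}.

Finally, let $X_0\in\Sigma\setminus\{0\}$, and let $\delta$ be the coordinate along the inward normal to $\{u>0\}$ at $X_0$. By \eqref{eq.coord},
\begin{equation}\label{eq.blow}
\eps^{-s}U(X_0+\eps X)\longrightarrow c_0\Big(\frac{\delta+\sqrt{\delta^2+y^2}}2\Big)^s\qquad\text{in }C^1_{\rm loc}(\{y>0\}).
\end{equation}

\section{Estimates for the direction of the gradient}\label{sec.est}

We work in $\cO=\{\rho_1\rho_2y>0\}$. Put
\[
\Phi=\varphi_1+\varphi_2,\qquad\theta=\varphi_2/\Phi,\qquad m=\theta\xi_1+(1-\theta)\xi_2.
\]
By \eqref{eq.metric}, on the unit sphere $\partial_{\rho_1}\xi_i=2\rho_1\tau_i(1-\xi_i)$ and $\partial_{\rho_2}\xi_i=-2\rho_2\tau_i\xi_i$. Differentiating \eqref{eq.U}, we find
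\begin{equation}\label{eq.mono}
U_{\rho_1}=M\rho_1(1-m)>0,\qquad U_{\rho_2}=-M\rho_2m<0,\qquad M=\frac{sU(w_1+w_2)}{z|X|^2}.
\end{equation}
Let $m_1=m$, $m_2=1-m$ and $\chi_i=m_i/\rho_i$. The calibration will depend on the $0$-homogeneous functions
\[
T=2|X|^2\,\nabla\log\chi_1\cdot\nabla\log\chi_2-2,\qquad G_i=|X|^2\Big(\frac{4\,\partial_{\rho_i}m_i}{\rho_im_i}-\frac{|\nabla m_i|^2}{m_i^2}\Big).
\]

\begin{lem}\label{lem.chi}
For $i=1,2$,
\[
\dv\big(y^aU_{\rho_i}^2\nabla\chi_i\big)=y^aU_{\rho_i}^2\Big(\frac{2+T}{|X|^2}-\frac{p_i-1}{\rho_i^2}\Big)\chi_i.
\]
\end{lem}

\begin{proof}
Let $\mathsf L=y^{-a}L_a$, $A_i=|U_{\rho_i}|$ and $A_0=\rho_2A_1+\rho_1A_2$. Differentiating $\mathsf LU=0$ gives
\[
\frac{\mathsf LA_i}{A_i}=\frac{p_i-1}{\rho_i^2}\quad(i=1,2),\qquad\frac{\mathsf LA_0}{A_0}=\frac{\mathsf LA_1}{A_1}+\frac{\mathsf LA_2}{A_2}.
\]
By \eqref{eq.mono}, $\chi_1=A_2/A_0$ and $\chi_2=A_1/A_0$. So $\psi=A_1A_2/A_0$ satisfies $\mathsf L\psi/\psi=2\nabla\log\chi_1\cdot\nabla\log\chi_2$. Since $\psi=A_i\chi_i$, the lemma follows.
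\end{proof}

\begin{prop}\label{prop.TG}
Assume \eqref{eq.range}. Then $T$ is bounded, $T\le\frac38$, and $T\le\frac15$ if $n=7$. For $i=1,2$ there is a smooth, bounded, $0$-homogeneous function $j_i\ge1$ in $\cO$ such that
\begin{equation}\label{eq.TG}
T\le j_i(n-4-j_i)-2,\qquad0\le G_i<j_i(j_i+4).
\end{equation}
Moreover, $\nabla\log(|X|\chi_i)\to0$ at $\Sigma\setminus\{0\}$.
\end{prop}

\begin{proof}
The bounds that we use are symmetric under the exchange of the two problems, which replaces $m$ by $1-m$ and $\theta$ by $1-\theta$. So it is enough to estimate $G_1$, and to estimate $T$ where $\theta\ge\frac12$. We write $\tau=\tau_1$.

{\bf Step 1.} Let $\partial_i=\partial/\partial\xi_i$. Then
\begin{equation}\label{eq.dm}
\partial_1m=\theta\Big(1-\frac{z\varphi_1'}\Phi\Big),\qquad\partial_2m=(1-\theta)\Big(1-\frac{z\varphi_2'}\Phi\Big).
\end{equation}
Both are nonnegative by \eqref{eq.slopes}. Put $e_i=\xi_i\partial_im/m$ and $f_i=(1-\xi_i)\partial_im/(1-m)$. By \eqref{eq.metric},
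\[
\partial_i\log(|X|\chi_1)=\frac{2e_i-1}{2\xi_i},\qquad\partial_i\log(|X|\chi_2)=\frac{1-2f_i}{2(1-\xi_i)}.
\]
As $z\to0$ we have $e_i,f_i\to\frac12$, which proves the last assertion. We also obtain
\begin{equation}\label{eq.formulas}
T=2\sum_{i=1}^2\tau_i(2e_i-1)(1-2f_i),\qquad G_1=4\sum_{i=1}^2\tau_i\,\frac{1-\xi_i}{\xi_i}\,e_i(2-e_i).
\end{equation}
Since $\varphi_1'\ge k_1\ge\varphi_1/\xi_1$ and $m=\xi_1-(1-\theta)z$, \eqref{eq.dm} gives $e_1\le\theta$. Using symmetry and $\xi_2\le m\le\xi_1$, we get
\[
0\le f_1\le e_1\le\theta,\qquad0\le e_2\le f_2\le1-\theta.
\]
In particular $T$ is bounded. Inserting these bounds in \eqref{eq.formulas} yields
\begin{gather}
T\le2\epsilon\big(\tau-(1-\tau)\epsilon\big)\qquad\text{if }\epsilon:=2\theta-1\ge0,\label{eq.T}\\
0\le G_1\le\frac{4\beta}\alpha\,\tau+8(1-\tau)H,\qquad H:=\frac{(1-\xi_2)\,\partial_2m}m.\label{eq.G}
\end{gather}

{\bf Step 2: $n\ge8$.} The inequality $zk_i\le\Phi$ gives $\ell_1k_2\le1+\varphi_1$ and $\ell_2k_1\le1+\varphi_2$. The first of these implies $\varphi_2\le\varphi_1(1+2\ell_2/\ell_1)$, that is, $\tau\le1-\epsilon$. By \eqref{eq.T},
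\[
T\le2\epsilon(1-\epsilon-\epsilon^2)\le\tfrac{10}{27}<\tfrac38.
\]
The second implies $\Phi\le(1+\varphi_2)/\tau_2$. Therefore
\[
1-\theta\le\frac{1+\tau}2,\qquad1-\frac{z\varphi_2'}\Phi\le1-\frac{\ell_2k_2}{1+\varphi_2}=\frac2{1+\varphi_2}.
\]
Since $\partial_1m\ge0$, we have $m\ge m|_{\ell_1=0}\ge\alpha\varphi_2/(1+\varphi_2)$. Also $1-\xi_2=\beta+\ell_2\le\beta\varphi_2$. Together these give $H\le(1+\tau)\beta/\alpha$, and so
\[
G_1\le\frac\beta\alpha\,(4\tau+8-8\tau^2)\le\frac{17}2\cdot\frac\beta\alpha.
\]
If $p\ge4$ and $q\ge3$, then \eqref{eq.alpha} bounds both $\beta/\alpha$ and $\alpha/\beta$ by $\frac23(n-4)$. In this case \eqref{eq.TG} holds with $j_i=n-\frac{19}4$ for all $n\ge8$. If $p\ge3$ and $q\ge2$, both ratios are at most $n-3$. In this case \eqref{eq.TG} holds with $j_i=n-\frac{22}5$ for all $n\ge11$.

{\bf Step 3: $n=7$, the bound on $T$.} We show that
\begin{equation}\label{eq.T7}
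4T\le\min\{\tau_1(2-\tau_1),\ \tau_2(2-\tau_2)\}\le\tfrac34.
\end{equation}
Assume $\epsilon\ge0$. By Lemma~\ref{lem.seven} and $z\le1$,
\[
\epsilon=\frac{k_2\ell_2-k_1\ell_1}{2+k_1\ell_1+k_2\ell_2}\le\frac{25-37\tau}{37-13\tau}\le\frac{7-10\tau}9.
\]
The last inequality amounts to $34-128\tau+130\tau^2\ge0$. Hence $\tau\le\bar\tau:=(7-9\epsilon)/10$.

For fixed $\epsilon$, consider
\[
\tau(2-\tau)-8\epsilon\big(\tau-(1-\tau)\epsilon\big)\qquad\text{and}\qquad1-\tau^2-8\epsilon\big(\tau-(1-\tau)\epsilon\big).
\]
Both functions are concave in $\tau$ and nonnegative at $\tau=0$. Their values at $\bar\tau$, multiplied by $100$, are
\[
91-614\epsilon+879\epsilon^2+720\epsilon^3\qquad\text{and}\qquad51-434\epsilon+879\epsilon^2+720\epsilon^3.
\]
Since $720\epsilon^3\ge360\epsilon^2-45\epsilon$, these are at least $91-659\epsilon+1239\epsilon^2$ and $51-479\epsilon+1239\epsilon^2$. Both quadratics have negative discriminant. With \eqref{eq.T}, this proves \eqref{eq.T7}.

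{\bf Step 4: $n=7$, the bound on $G_1$.} We claim that $H\le\frac32$. Put $c=\varphi_1/\xi_1$ and $D=\varphi_2+c\xi_2$, so that $\Phi=D+cz$ and $m\Phi=\xi_1D$. Since $\varphi_2'\ge k_2\ge2$ and $\alpha\ge\frac13$,
\[
\frac{\partial_2m}m\le\frac cD\cdot\frac{D+(c-2)z}{D+cz},\qquad D\ge1+\tfrac13\min\{c,2\}.
\]
If $c\le2$, then $H\le c/D\le\frac65$.

If $c\ge2$, the first bound decreases with $D\ge\frac53$. Hence
\[
H\le\frac{3c}5(1-\xi_2)\,g(\xi_1-\xi_2),\qquad g(z)=1-\frac{6z}{5+3cz}.
\]
Because $z\ge\frac13-\xi_2$,
\[
-\frac{g'}g=\frac{30}{(5+3cz)(5+3(c-2)z)}\le\frac6{5+6z}\le\frac1{1-\xi_2}.
\]
So, for fixed $c$ and $\xi_1$, the bound on $H$ is largest at $\xi_2=0$. There it increases with $\varphi_1$, and $\varphi_1\le1+\frac{25}6(\xi_1-\frac13)$. We get
\[
H\le\frac{3\varphi_1}{5\xi_1}\Big(1-\frac{6\xi_1}{5+3\varphi_1}\Big)\le\frac{(75\xi_1-7)(39\xi_1+23)}{30\xi_1(75\xi_1+23)}\le\frac32.
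\]
The last inequality is $450\xi_1^2-417\xi_1+161\ge0$, and this quadratic has negative discriminant. The claim is proved.

By \eqref{eq.G} and symmetry, $G_i\le12-4\tau_i$. Take $j_i=2-\tau_i/2$. Then $j_i(j_i+4)>12-4\tau_i$ and $j_i(3-j_i)-2=\tau_i(2-\tau_i)/4$. So \eqref{eq.TG} follows from \eqref{eq.T7}.
\end{proof}

\section{The calibration}\label{sec.cal}

We assume \eqref{eq.range} and fix $i\in\{1,2\}$. The choice $i=1$ handles competitors above $U$, and $i=2$ those below $U$. We drop the index from $\rho_i,\chi_i,G_i,j_i$, and write
\[
P=p_i,\qquad A=U_\rho,\qquad\be=\nabla\rho,\qquad r=\rho^2/|X|^2,\qquad\bg=\rho\nabla\log m_i.
\]
Let $Z$ denote the variables outside the $i$-th block, including $y$. For a vector $\mathbf v$ we put $v_\rho=\mathbf v\cdot\be$. Note that
\begin{equation}\label{eq.g}
\bg\cdot X=0,\qquad rG=4g_\rho-|\bg|^2,\qquad\be-\bg=-\rho\nabla\log\chi.
\end{equation}
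Since $G\ge0$, we have $|\bg|\le4$.

\subsection{Two auxiliary functions}
The variables $E\in[0,\frac12]$ and $\lambda\in[0,1]$ will always be related by $\lambda^2=1-2E$.

\begin{lem}\label{lem.prof}
There are bounded smooth functions $B(E,X)$ and $h(E,X)$ on $[0,\frac12]\times\cO$, polynomial in $E$, $0$-homogeneous in $X$ and vanishing at $E=0$, such that for $E>0$
\begin{align}
2\lambda^2h-\frac{\lambda^2h^2}{2E}&\ge r(4EB+B^2-GE^2),\label{eq.p1}\\
S:=r\big(nB-(G+2+T)E\big)-\lambda^2h_E+Ph&>0.\label{eq.p2}
\end{align}
\end{lem}

\begin{proof}
{\bf Step 1.} We find polynomials $B_0(E)$ and $h_0(E)\ge0$ that satisfy the two inequalities with $r$ replaced by $1$ and $G$ by $0$. Let $S_0$ be the corresponding value of $S$.

If $n\le10$, then $P\ge3$, and we take
\[
B_0=E\lambda^2\big(\tfrac85-2E\big),\qquad h_0=E^2\big(\tfrac92-5E\big).
\]
The difference of the two sides of \eqref{eq.p1} is $E^2\lambda^2$ times
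\[
0.04-0.605E+5.7E^2-4.5E^3\ge0.04-0.605E+3.45E^2>0.
\]
For $n=7$ we use $T\le\frac15$ and get $S_0\ge E^2(10.1-17E)>0$. For $n\ge8$ we use $T\le\frac38$ and get $S_0\ge E(1.425+4.9E-13E^2)>0$.

If $n\ge11$, we take $B_0=E\lambda^2$ and $h_0=4E^2$. The difference in \eqref{eq.p1} is $3E^2\lambda^4$, and $S_0=E\big((n-8)\lambda^2+4PE-2-T\big)\ge E(1-T)>0$.

{\bf Step 2.} Let $\vartheta=1-G/(j(j+4))\in(0,1]$, and set
\[
B=\vartheta B_0+(1-\vartheta)jE,\qquad h=r\vartheta h_0.
\]
By convexity, $4EB+B^2-GE^2\le\vartheta(4EB_0+B_0^2)$. Since $r\vartheta\le1$, \eqref{eq.p1} follows from Step 1. Finally, by \eqref{eq.TG},
\[
S=r\vartheta S_0+r(1-\vartheta)E\big(j(n-4-j)-2-T\big)>0.\qedhere
\]
\end{proof}

\subsection{The vector field}
By \eqref{eq.U} and \eqref{eq.mono}, $U$ increases to $\infty$ as $\rho_1\to\infty$, and it decreases to $0$ as $\rho_2\to\infty$. Both limits are uniform for bounded $Z$.

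Consider a pair $(\tilde X,t)$ with $\tilde X\in\cO$, where $t\ge U(\tilde X)$ if $i=1$, and $0<t\le U(\tilde X)$ if $i=2$. Let $\tilde\rho$ be the value of $\rho$ at $\tilde X$. There is a unique \emph{base point}
\[
X=\tilde X+(\rho-\tilde\rho)\be,\qquad\rho\ge\tilde\rho,\qquad U(X)=t.
\]
Put $\lambda=\tilde\rho/\rho$. Evaluating all functions at the base point, we define
\[
\bc=-E\bg+\frac{B\rho X}{|X|^2},\qquad\bb=E\be+\bc,
\]
and
\[
\bp(\tilde X,t)=A\lambda(1-c_\rho-h)\,\be+\nabla_ZU-A\bc_Z,\qquad Q(\tilde X,t)=|\nabla U|^2-2A\,\bb\cdot\nabla U.
\]
These are smooth up to the graph $t=U(\tilde X)$. On the graph, $\bp=\nabla U$ and $Q=|\nabla U|^2$.

\begin{lem}\label{lem.field}
We have $Q\ge|\bp|^2$ and
\begin{equation}\label{eq.div}
\dv_{\tilde X}(2y^a\bp)+\partial_t(y^aQ)=-\frac{2y^aAS}\rho.
\end{equation}
\end{lem}

\begin{proof}
{\bf Step 1.} Expanding the definitions,
\begin{align*}
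\frac{Q-|\bp|^2}{A^2}&=\lambda^2-2c_\rho-|\bc|^2+c_\rho^2-\lambda^2(1-c_\rho-h)^2\\
&=2\lambda^2h-\frac{\lambda^2h^2}{2E}-\big(4Ec_\rho+|\bc|^2\big)+\frac{(2Ec_\rho-\lambda^2h)^2}{2E}.
\end{align*}
By \eqref{eq.g}, $4Ec_\rho+|\bc|^2=r(4EB+B^2-GE^2)$. So \eqref{eq.p1} gives $Q\ge|\bp|^2$.

{\bf Step 2.} We use $(\tilde\rho,\rho,Z)$ as coordinates in place of $(\tilde\rho,t,Z)$. Then $\partial_t$ becomes $A^{-1}\partial_\rho$, and $\nabla_Z$ becomes $\nabla_Z-A^{-1}\nabla_ZU\,\partial_\rho$. The left-hand side of \eqref{eq.div}, multiplied by $A$, is therefore
\begin{multline*}
\frac{2y^aA^2}\rho\,\lambda^{1-P}\partial_\lambda\big(\lambda^P(1-c_\rho-h)\big)+\dv_Z\big(2y^a(A\nabla_ZU-A^2\bb_Z)\big)\\
+y^a\partial_\rho\big(A^2-|\nabla_ZU|^2-2A^2b_\rho\big).
\end{multline*}
Since $L_aU=0$,
\[
\dv_Z(2y^aA\nabla_ZU)+y^a\partial_\rho(A^2-|\nabla_ZU|^2)=-2(P-1)y^aA^2/\rho.
\]
Write $\dv_*\mathbf v=(y^aA^2)^{-1}\dv_X(y^aA^2\mathbf v)$, with $\tilde\rho$ held fixed. Then the left-hand side of \eqref{eq.div} equals $2y^aA/\rho$ times
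\begin{equation}\label{eq.br}
P(1-c_\rho-h)+\lambda^2\partial_E(c_\rho+h)-(P-1)(1-E-c_\rho)-\rho\dv_*\bb.
\end{equation}

By homogeneity, $\dv_*X=n$. By Lemma~\ref{lem.chi} and \eqref{eq.g},
\begin{align*}
\rho\dv_*(\be-\bg)&=1-g_\rho+P-1-(2+T)r+|\be-\bg|^2\\
&=P+1+g_\rho-r(G+2+T).
\end{align*}
Using $\rho\,\partial_\rho E=\lambda^2$ and $c_\rho=rB-Eg_\rho$, we get
\begin{align*}
\rho\dv_*\bb&=\lambda^2(1-g_\rho)+E\big(P+1+g_\rho-r(G+2+T)\big)+r\big((n-1)B+\lambda^2B_E\big)\\
&=\lambda^2(1+\partial_Ec_\rho)+(P+1)E-c_\rho+r\big(nB-(G+2+T)E\big).
\end{align*}
So \eqref{eq.br} equals $-S$.
\end{proof}

\subsection{Minimality}
The next proposition turns Lemma~\ref{lem.field} into an energy inequality. The volume term arises as the flux of the field through the levels $t\downarrow0$.

\begin{prop}\label{prop.onesided}
Let $V-U$ be bounded, compactly supported and of finite energy. Assume that $V\ge U$ if $i=1$, and that $0\le V\le U$ if $i=2$. Then
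\begin{equation}\label{eq.final}
\I(V)-\I(U)\ge d_s\int_{\cO}\int_{U(\tilde X)}^{V(\tilde X)}\frac{2y^aAS}\rho\,dt\,d\tilde X.
\end{equation}
The inner integral is positive wherever $V\ne U$.
\end{prop}

\begin{proof}
The last assertion holds because $S>0$ and $A$ has the sign of $V-U$.

{\bf Step 1.} Let $\zeta(t)$ be smooth and nondecreasing, with $\zeta=0$ for $t\le t_0$ and $\zeta=1$ for $t\ge2t_0$, where $t_0>0$. Set
\[
\Theta(\tilde X)=\int_{U(\tilde X)}^{V(\tilde X)}2y^a\zeta(t)\,\bp(\tilde X,t)\,dt.
\]
By \eqref{eq.div} and the chain rule, in $\cO$ we have
\[
\dv\Theta=y^a\zeta(V)\big(2\bp\cdot\nabla V-Q\big)\big|_{t=V}-y^a\zeta(U)|\nabla U|^2+\int_U^Vy^a\Big(\zeta'Q-\zeta\frac{2AS}\rho\Big)dt.
\]
The base points that occur here lie in a compact subset of $\{U>0\}\subset\overline{\R^{n+1}_+}$. On that set, $U$ and $\log m_i$ are smooth in $(x,y^2)$, and $A/\rho$ is bounded. Hence $\dv\Theta$ is integrable, $|\Theta|\le Cy^a$, and the vertical component of $\Theta$ is $O(y^{1+a})$.

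The field $\Theta$ has bounded support, and the sets $\{\rho_1=0\}$ and $\{\rho_2=0\}$ have codimension at least two. It follows that $\int_\cO\dv\Theta=0$. By Lemma~\ref{lem.field}, $2\bp\cdot\nabla V-Q\le|\nabla V|^2$. So
\begin{equation}\label{eq.cut}
\int y^a\big(\zeta(V)|\nabla V|^2-\zeta(U)|\nabla U|^2\big)+\int\zeta'(t)\mathcal F(t)\,dt\ge\int_\cO\int_U^V\zeta\,\frac{2y^aAS}\rho\,dt\,d\tilde X,
\end{equation}
where
\[
\mathcal F(t)=\int y^aQ(\tilde X,t)\big(\chi_{\{V>t\}}-\chi_{\{U>t\}}\big)\,d\tilde X.
\]

{\bf Step 2.} Let $v=V(\cdot,0)$. We claim that
\begin{equation}\label{eq.flux}
d_s\mathcal F(t)\longrightarrow\Lambda^2\int\big(\chi_{\{v>0\}}-\chi_{\{u>0\}}\big)\,dx\qquad\text{as }t\downarrow0.
\end{equation}
Write $t=c_0\eps^s$ and $\tilde X=(x,\eps\bar y)$. Then
\[
\mathcal F(t)=\iint\bar y^{\,a}\,\eps^{2-2s}Q\,\big(\chi_{\{V>t\}}-\chi_{\{U>t\}}\big)\,d\bar y\,dx,
\]
with $x$ in a bounded set. Since $\bb$ is bounded, \eqref{eq.grad} at the base point gives $\eps^{2-2s}Q\le C/(1+\bar y^2)$. So we may pass to the limit under the integral.

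For almost every $x$, the Cauchy--Schwarz inequality gives $V(x,y)=v(x)+o(y^s)$ as $y\downarrow0$. The same holds for $U$. Hence the difference of characteristic functions equals $\chi_{\{v>0\}}(x)-\chi_{\{u>0\}}(x)$ for small $\eps$.

Suppose that this number is not zero. Let $X_0\in\Sigma\setminus\{0\}$ be the point reached from $(x,0)$ in the direction $\be$. By \eqref{eq.blow} and monotonicity in $\rho$, the rescaled base point $(X-X_0)/\eps$ converges to the point of height $\bar y$ where $\delta+\sqrt{\delta^2+\bar y^2}=2$. Thus
\[
\eps^{2-2s}|\nabla U(X)|^2\longrightarrow\frac{c_0^2s^2}{1+\bar y^2/4}.
\]
Moreover,
\[
\bb=-E\rho\nabla\log(|X|\chi)+(E+B)\frac{\rho X}{|X|^2}.
\]
The first term tends to $0$ by Proposition~\ref{prop.TG}, and $X\cdot\nabla U=st$. So $\eps^{2-2s}A\,\bb\cdot\nabla U\to0$. The claim now follows from
\[
d_s\int_0^\infty\frac{c_0^2s^2\,\bar y^{1-2s}}{1+\bar y^2/4}\,d\bar y=d_s\,c_0^2s^2\,2^{1-2s}\,\Gamma(s)\Gamma(1-s)=\Lambda^2.
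\]

Multiplying \eqref{eq.cut} by $d_s$, letting $t_0\downarrow0$ and using \eqref{eq.flux}, we obtain \eqref{eq.final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Let $V-U$ be compactly supported and of finite energy. In a large half-ball, truncate $V$ from below at $0$ and from above at a constant larger than the supremum of $U$ there. This does not increase the energy. Since
\[
\I(V)+\I(U)=\I(\max\{V,U\})+\I(\min\{V,U\}),
\]
Proposition~\ref{prop.onesided} with $i=1$ and $i=2$ gives $\I(V)\ge\I(U)$. By \eqref{eq.equiv}, $u$ is a global minimizer.

Suppose now that $\J_B(u+w)=\J_B(u)$ for an admissible $w$, and let $W$ be the extension of $w$. Apply the argument above to the minimizing sequence of Lemma~\ref{lem.ext}, which eventually agrees with $W$ on each compact set. The right-hand sides of \eqref{eq.final} must tend to zero. So $W=0$, and hence $w=0$.
\end{proof}

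\begin{proof}[Proof of Corollary~\ref{cor.seven}]
For $n\ge7$, the minimizer with $(p,q)=(n-3,3)$ has an isolated singularity at the origin. Next, extend the minimizer with $(p,q)=(4,3)$ to $\R^7\times\R^{n-7}$, constant in the new variables. Integrating $\I(V)\ge\I(U)$ over the slices and using \eqref{eq.equiv}, we see that it is a global minimizer. Its singular set is $\{0\}\times\R^{n-7}$.
\end{proof}

\end{document}
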